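\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label={\rm(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\be}{\mathbf{e}_1}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Blow-up for the 3D and 4D mass-critical ZK equations]
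{On the stable blow-up dynamics in the energy space for the 3D and 4D
mass-critical Zakharov--Kuznetsov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mass-critical Zakharov--Kuznetsov equation
\[
\partial_tu+\partial_{x_1}(\Delta u+f(u))=0,
\]
with $f(u)=|u|^{4/3}u$ on $\R^3$ and $f(u)=u^2$ on $\R^4$. We prove that every
$H^1$ solution with negative energy and mass slightly above that of the ground
state blows up at a finite time $T$, with
$\|\nabla u(t)\|_{L^2}\sim C(T-t)^{-\beta}$ for an explicit universal exponent
$\beta\in(\frac13,1)$. This behavior is stable under $H^1$ perturbations of the
data. Any other finite time blow-up in this range of masses is faster than
$((T-t)|\log(T-t)|)^{-1}$. In contrast with dimensions one and two, no decay
of the initial data is required.

The starting point is the modulation law found by Chen--Lan--Yuan~\cite{CLY} in
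dimension two. We combine it with a monotonicity formula at the scaling of the
energy, and with a spectral analysis of the linearized flow which needs no
numerical computation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $d\in\{3,4\}$ and $p=1+\frac4d$. Consider the Zakharov--Kuznetsov (ZK)
equation
\begin{equation}\label{CP}
\partial_tu+\partial_{x_1}(\Delta u+f(u))=0,\quad (t,x)\in[0,T)\times\R^d,
\qquad
f(u)=\begin{cases}|u|^{\frac43}u,&d=3,\\ u^2,&d=4,\end{cases}
\end{equation}
where $u$ is real-valued and $x=(x_1,x')\in\R\times\R^{d-1}$. Each $u_0\in H^1$
generates a maximal solution $u\in C([0,T);H^1)$ (see
Proposition~\ref{Prop:Cauchy}), and
\begin{equation}\label{blowcri}
T<\infty\Longrightarrow\lim_{t\uparrow T}\|\nabla u(t)\|_{L^2}=\infty.
\end{equation}
The flow preserves the mass $\int u^2$ and the energy
\[
E(u)=\int\Big(\frac12|\nabla u|^2-\frac{uf(u)}{p+1}\Big).
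\]
The equation is \emph{mass-critical}, since its scaling
$u\mapsto\lambda^{d/2}u(\lambda^3t,\lambda x)$ does not change the mass.

Let $Q$ be the \emph{ground state}, that is, the positive radial $H^1$ solution
of $-\Delta Q+Q=Q^p$. By the sharp Gagliardo--Nirenberg inequality~\cite{W83},
solutions with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ are global. We describe the formation
of singularities just above this threshold. With
$\Lambda=\frac d2+y\cdot\nabla$, set
\begin{equation}\label{theta}
F(y')=\int_\R\Lambda Q(y_1,y')\dd y_1,\qquad
\theta=\frac{2\int_{\R^{d-1}}(1+|\xi|^2)^{-1}|\widehat F|^2\dd\xi}
{\int_{\R^{d-1}}|\widehat F|^2\dd\xi},\qquad \beta=\frac1{3-\theta}.
\end{equation}
Since $\int F=-\frac d2\int Q\neq0$, we have $0<\theta<2$ and $\frac13<\beta<1$.

\begin{definition}\label{def:stable}
For $\alpha>0$, let
$\mathcal B_\alpha=\{u_0\in H^1:\|u_0\|_{L^2}<\|Q\|_{L^2}+\alpha\}$.
A solution \emph{blows up in the stable regime} if $T<\infty$ and there are a
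constant $\ell>0$, a sign $\pm$ and $C^1$ functions $\lambda(t)>0$,
$x(t)\in\R^d$ such that, as $t\uparrow T$,
\[
\pm\lambda^{\frac d2}(t)\,u(t,\lambda(t)\cdot+x(t))\to Q\ \text{ in }\dot H^1,
\qquad\frac{\lambda(t)}{(T-t)^\beta}\to\ell,\qquad
\lambda^2\frac{{\rm d}x_1}{{\rm d}t}\to1,
\]
and $x_2(t),\dots,x_d(t)$ have finite limits. In particular,
\[
\|\nabla u(t)\|_{L^2}=\frac{\|\nabla Q\|_{L^2}+o(1)}{\ell\,(T-t)^\beta}.
\]
\end{definition}

The first result is a dichotomy for finite time blow-up in $\mathcal B_\alpha$.

\begin{theorem}\label{MT}
There exists $\alpha>0$ with the following property. If
$u_0\in\mathcal B_\alpha$ and the corresponding solution of~\eqref{CP} has
$T<\infty$, then exactly one of the following holds.
\begin{description}
\item[Stable] The solution blows up in the stable regime.
\item[Fast] $(T-t)\,|\log(T-t)|\,\|\nabla u(t)\|_{L^2}\to\infty$ as
$t\uparrow T$.
\end{description}
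Moreover, the set of $u_0\in\mathcal B_\alpha$ whose solution blows up in the
stable regime is open in $H^1$.
\end{theorem}

The second result shows that negative energy forces the first scenario.

\begin{theorem}\label{MT2}
Let $\alpha$ be as in Theorem~\ref{MT}. If $u_0\in\mathcal B_\alpha$ and
$E(u_0)<0$, then the corresponding solution of~\eqref{CP} blows up in finite
time, in the stable regime.
\end{theorem}

\begin{remark}
Theorem~\ref{MT2} applies to $u_0=(1+\delta)Q$ for small $\delta>0$. To our
knowledge, the existence of a blow-up solution of~\eqref{CP} was open in both
dimensions. Klein--Roudenko--Stoilov~\cite[Conjecture~1(b)]{KRS} conjectured
finite time blow-up for smooth, localized, single-peak data of negative energy
when $d=3$. They also derived the exponent~\eqref{theta} formally, and computed
$\beta\approx0.644$ for $d=3$ and $\beta\approx0.577$ for $d=4$.
Theorem~\ref{MT2} proves these predictions near the threshold mass, for all
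$H^1$ data. The numerical values are not used below. They indicate that
$\beta>\frac12$, in which case $x_1(t)\to\infty$.
\end{remark}

\begin{remark}
The gap between the two rates in Theorem~\ref{MT} does not exist in lower
dimensions. Data close to $Q$ in $H^1$ produce the rate $(T-t)^{-\nu}$ for every
$\nu>\frac{11}{13}$ when $d=1$~\cite{MMR3}, and for every $\nu>\frac12$ when
$d=2$~\cite{Boz}.
\end{remark}

\begin{remark}
We do not claim that the Fast scenario occurs. Large masses and zero energy are
not covered by Theorem~\ref{MT2}. The restriction $d\le4$ enters through the
Cauchy theory, the inequality $p\ge2$ and the embedding $H^1\subset L^4$.
\end{remark}

\subsection{Related results}
For $d=1$, the mass-critical equation is the quintic Korteweg--de Vries
equation. Merle~\cite{Merle} proved that negative energy solutions with slightly
supercritical mass blow up in finite or infinite time. Under a decay assumption
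on the right, Martel--Merle~\cite{MM} showed that the time is finite, and
Martel--Merle--Rapha\"el~\cite{MMR} classified the flow near the soliton. Our
statements are closer to those known for the mass-critical Schr\"odinger
equation, where the log-log law holds for negative energy $H^1$ data near the
threshold mass~\cite{MR1,MR2}, is stable, and is separated from the other
rates~\cite{Ra}.

For the 2D cubic ZK equation, blow-up in finite or infinite time is due to
Farah--Holmer--Roudenko--Yang~\cite{FHRY}. Finite time blow-up with the rate
$(T-t)^{-1/(3-\theta)}$ was obtained by Chen--Lan--Yuan~\cite{CLY} and,
independently, by Bozgan--Ghoul--Masmoudi--Yang~\cite{BGMY}. These are the works
closest to ours. Both assume polynomial decay of the data on the right, and both
rely on a virial coercivity property whose verification uses a computer (see
also~\cite{HR}). The threshold mass is studied in~\cite{CLY2,LY}.

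For~\eqref{CP}, the Cauchy problem was treated by Linares--Ramos~\cite{LR} when
$d=3$ and by Herr--Kinoshita~\cite{HK} when $d=4$. Blow-up has been investigated
formally and numerically in~\cite{KRS}. For asymptotic stability in the
mass-subcritical quadratic cases, again with numerical spectral input,
see~\cite{CMPS,FHRY2}.

\subsection{Comments on the proof}
Following~\cite{MMR,CLY}, we write the rescaled solution as $Q_b+\ve$, where
$Q_b\approx Q+bP$, and use the time ${\rm d}s={\rm d}t/\lambda^3$. The idea that
we take from~\cite{CLY} is that the transverse shape of the tail of $P$ changes
the modulation system into
\[
\frac{\lambda_s}\lambda=-b,\qquad b_s+\theta b^2=0,
\]
with $\theta<2$, whereas $\theta=2$ for $d=1$. To justify this system, one has
to show that a local norm $\cN$ of $\ve$, divided by $\lambda^\theta$, is
integrable in $s$. In~\cite{CLY}, this comes from a weighted energy-virial
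functional and from the decay of the data.

We exploit the strict inequality $\theta<2$. The energy scales like $\lambda^2$.
Hence the flux of energy which reaches the soliton from the right controls
$\lambda^{-2}\int(|\nabla\tilde z|^2+\lambda^2\tilde z^2)$ on a slab
$|y_1|\lesssim1$, where $\tilde z$ is the rescaled incoming wave. With at least
two transverse variables, this bounds the local norm of $\tilde z$ up to a
logarithm. We are thus able to estimate
\[
\int\frac{\cN}{\lambda^2|\log\lambda|}\dd s
\]
for arbitrary $H^1$ data, which is more than the modulation system requires.
For $d=2$, the same reasoning only gives the weight $\lambda^{-1}$, which is
insufficient because $\theta\approx1.66$.

Two further ingredients are needed. First, to isolate the incoming wave, we
subtract a small exact solution $z$ and estimate the rest in the exponentially
weighted spaces of Pego--Weinstein~\cite{PW}. This splitting goes back to
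Mizumachi~\cite{Miz}; see also~\cite{MT,MMR3}. Exponential weights do not
tolerate a change of scale. We therefore freeze the scale on intervals of
bounded length and, at the end of each interval, move the far right part of the
remainder into $z$. Second, we replace the virial coercivity by a direct proof
that the linearized operator has no nonzero eigenvalue in the closed right
half-plane. It combines an argument of Agmon~\cite{Agmon} with analytic
continuation on the complex characteristic variety, in the spirit of
Rellich-type theorems~\cite{Hor}. We also use the cone of half-angle $\frac\pi3$
from~\cite{CMPS} and the symmetrizing coordinates of~\cite{GH}.

\subsection{Outline of the article}
Section~\ref{S:Pre} contains the profiles and the facts on the Cauchy problem
that we need. The modulation equations are derived in Section~\ref{S:Modu}, and
the linearized flow is studied in Section~\ref{S:Lin}. The main estimate on
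$\ve$ is proved in Section~\ref{S:Mono}. Theorems~\ref{MT} and~\ref{MT2} follow
in Sections~\ref{S:End} and~\ref{S:End2}. Appendix~\ref{App} supplies the local
theory for $d=3$.

\section{Preliminaries}\label{S:Pre}

\subsection{Notation and conventions}
We write $(\cdot,\cdot)$ for the $L^2$ pairing, $\be=(1,0,\dots,0)$,
$y_1^+=\max(y_1,0)$, and $A\approx B$ if $A\lesssim B\lesssim A$. For
$\lambda,r>0$ and $x\in\R^d$, let
\[
\cS_{\lambda,x}v(y)=\lambda^{\frac d2}v(\lambda y+x),\qquad
v^{[r]}(y)=r^{-\frac d2}v(y/r).
\]
The space $H^k_c$ has the norm $\|e^{cy_1}v\|_{H^k}$, and $L^2_c=H^0_c$. We fix
$a=\frac1{20}$, and a smooth function $\chi:\R\to[0,1]$ equal to $0$ on
$(-\infty,1]$ and to $1$ on $[2,\infty)$. By the H\"older and Sobolev
inequalities,
\begin{equation}\label{Holder}
\|gv\|_{L^2}\lesssim\|g\|_{L^d}\|v\|_{H^1},\qquad
\big\||v|^{p-1}\big\|_{L^d}=\|v\|_{L^4}^{p-1}\lesssim\|v\|_{H^1}^{p-1}.
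\end{equation}

\subsection{The linearized operator}
Let $V=f'(Q)$ and $\cL=-\Delta+1-V$. All derivatives of $Q$ and $V$ are
$O(e^{-|y|})$, and $E(Q)=0$. The following facts are
classical~\cite{W85,Kwong}.

\begin{proposition}\label{Prop:L}
The kernel of $\cL$ in $L^2$ is spanned by $\partial_1Q,\dots,\partial_dQ$. We
have $\cL\Lambda Q=-2Q$ and $(\Lambda Q,Q)=0$. If $v\in H^1$ and $(v,Q)=0$, then
$(\cL v,v)\ge0$, with equality only if $v\in{\rm Span}(\Lambda Q,\nabla Q)$.
\end{proposition}

The next two lemmas extend~\cite[\S2]{CLY} to $d=3,4$. Their leading order
identities appear formally in~\cite[\S2]{KRS}.

\begin{lemma}[Non-localized profile]\label{le:P}
There is a smooth function $P$, even in each of $y_2,\dots,y_d$, such that
\[
\partial_1\cL P=\Lambda Q,\qquad (P,Q)=\tfrac14\|F\|_{L^2}^2,\qquad
|\partial^\gamma P(y)|\lesssim_\gamma e^{-\frac12(y_1^++|y'|)}
\quad\text{for all }\gamma\in\mathbb N^d.
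\]
As $y_1\to-\infty$, $P$ converges with its derivatives to
$P_-=-(1-\Delta_{y'})^{-1}F$.
\end{lemma}

\begin{proof}
Let $P_0=-\int_{y_1}^\infty(1-\Delta)^{-1}\Lambda Q$. Since
$V\partial_jQ=(1-\Delta)\partial_jQ$, we have
\[
(VP_0,\partial_jQ)=-\Big(\int_{y_1}^\infty\Lambda Q,\partial_jQ\Big)=0,
\]
by $(\Lambda Q,Q)=0$ if $j=1$ and by parity if $j\ge2$. Hence $\cL P_1=VP_0$ has
a unique solution $P_1\in H^\infty$ orthogonal to $\nabla Q$. The functions
$(1-\Delta)^{-1}\Lambda Q$ and $P_1=(1-\Delta)^{-1}(VP_0+VP_1)$ are
$O(e^{-3|y|/4})$ with all their derivatives. So $P=P_0+P_1$ has the stated
parity, bounds and limit, and $\cL P=-\int_{y_1}^\infty\Lambda Q$. Finally,
$(P,Q)=-\frac12(\cL P,\Lambda Q)=\frac14\|F\|_{L^2}^2$.
\end{proof}

We set
\[
\cV={\rm Span}(P,\Lambda Q,\partial_1Q,\dots,\partial_dQ),\qquad
\cZ=\{Q,\Lambda Q,\partial_1Q,\dots,\partial_dQ\}.
\]
The elements of $\cZ$ are mutually orthogonal and $(P,Q)>0$. Therefore
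\begin{equation}\label{nondeg}
v\in\cV\ \text{ and }\ (v,Z)=0\text{ for all }Z\in\cZ
\quad\Longrightarrow\quad v=0.
\end{equation}

\subsection{The localized profile}
For small $b$, let $\chi_b(y_1)=\chi(|b|^{1/2}y_1+3)$ and
\[
Q_b=Q+bP\chi_b,\qquad
\Psi_b=-b\Lambda Q_b+\partial_1(-\Delta Q_b+Q_b-f(Q_b)).
\]

\begin{lemma}\label{le:Qb}
The following estimates hold uniformly for $c\in[\frac a2,2a]$.
\begin{enumerate}
\item $\|Q_b-Q\|_{H^1}\lesssim|b|^{3/4}$,
$|Q_b|\lesssim e^{-\frac12(y_1^++|y'|)}$, and
\[
\|\Lambda(Q_b-Q)\|_{L^2_c}+\|\nabla(Q_b-Q)\|_{L^2_c}
+\|\partial_bQ_b-P\|_{L^2_c}\lesssim|b|.
\]
\item $\|\Psi_b\|_{H^{-1}_c}\lesssim b^2$ and
$(\Psi_b,Q)=-\theta(P,Q)b^2+O(|b|^{7/3})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{le:P} and
$\partial_bQ_b=P(\chi_b+\frac12y_1\chi_b')$, because $\chi_b=1$ for
$y_1\ge-|b|^{-1/2}$ and $\chi_b=0$ for $y_1\le-2|b|^{-1/2}$. For the same
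reason, up to an error $O(|b|^3)$ in $H^{-1}_c$,
\[
\Psi_b=-b^2\Lambda P-\partial_1\big(f(Q+bP)-f(Q)-bVP\big).
\]
The last bracket equals $\frac12b^2f''(Q)P^2+O(|bP|^{7/3})$. This gives the
first bound in (ii), and
\[
(\Psi_b,Q)=b^2\Big((P,\Lambda Q)+\frac12\int P^2\partial_1V\Big)
+O(|b|^{7/3}).
\]
Using $\Lambda Q=\partial_1\cL P$ and integrating by parts, the coefficient of
$b^2$ is
\[
(P,\partial_1(1-\Delta)P)=-\frac12\int(P_-^2+|\nabla P_-|^2)\dd y'
=-\frac\theta4\|F\|^2_{L^2}=-\theta(P,Q).\qedhere
\]
\end{proof}

\subsection{The Cauchy problem}
Let $m=\frac85$ if $d=3$ and $m=4$ if $d=4$.

\begin{proposition}\label{Prop:Cauchy}
Equation~\eqref{CP} is locally well-posed in $H^1$, with uniqueness in the space
of the contraction argument and an existence time depending only on
$\|u_0\|_{H^1}$. On compact subintervals of $[0,T)$, the solution depends
continuously on $u_0$ in $C_tH^1$. If $u_0\in H^m$, then $u\in C([0,T);H^m)$.
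\end{proposition}

For $d=4$, this is~\cite[Theorem~1.1]{HK}; persistence of regularity follows as
usual from the bilinear estimate~\cite[Theorem~3.1]{HK}. For $d=3$, the
statement is slightly stronger than the one in~\cite{LR}, and we prove it in
Appendix~\ref{App}.

We need two consequences of Kato's identities~\cite{Kato}. Let
\[
\mathfrak h(z)=|\nabla z|^2+z^2-\tfrac2{p+1}zf(z).
\]

\begin{lemma}\label{le:Kato}
Mass and energy are conserved, and the following hold.
\begin{enumerate}
\item Let $z$ be an $H^1$ solution with sufficiently small mass. Let
$\phi(t,x_1)$ satisfy $\phi'=\partial_{x_1}\phi>0$, and assume that
$\phi,\partial_t\phi,\phi',\phi'',\phi'''$ and $(\phi'')^2/\phi'$ are continuous
and bounded. Then, in the integrated sense,
\[
\frac{{\rm d}}{{\rm d}t}\int\mathfrak h(z)\phi\le\int\mathfrak h(z)\partial_t\phi
+\int(|\nabla z|^2+z^2)\Big(|\phi'''|+\frac{(\phi'')^2}{\phi'}\Big).
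\]
\item Let $c>0$, and let $u,z$ be $H^1$ solutions on $[0,t_0]$ with
$u(0)-z(0)\in L^2_c$. Then
$u-z\in L^\infty(0,t_0;L^2_c)\cap L^2(0,t_0;H^1_c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). Omitting the terms in $\partial_t\phi$, regular solutions satisfy
\begin{equation}\label{massid}
\frac{{\rm d}}{{\rm d}t}\int z^2\phi=-\int\big(|\nabla z|^2+2(\partial_1z)^2\big)\phi'
+\int z^2\phi'''+\frac{2p}{p+1}\int zf(z)\phi'
\end{equation}
and
\begin{align*}
\frac{{\rm d}}{{\rm d}t}\int(\mathfrak h(z)-z^2)\phi
={}&-\int\big((\Delta z+f(z))^2+2|\nabla\partial_1z|^2\big)\phi'\\
&+\int(\partial_1z)^2\phi'''+2\int f'(z)(\partial_1z)^2\phi'.
\end{align*}
For $v=z$ and $v=\partial_1z$, the Sobolev inequality applied to
$v\sqrt{\phi'}$ gives
\[
\int|z|^{p-1}v^2\phi'\lesssim\|z\|_{L^2}^{p-1}
\int\Big(|\nabla v|^2\phi'+v^2\frac{(\phi'')^2}{\phi'}\Big).
\]
For small mass, the gradient terms are absorbed and the inequality follows.

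If $z\in C_tH^m$, we make this computation on a mollification $z_\epsilon$. It
solves~\eqref{CP} with the source
$\partial_1(f(z_\epsilon)-f(z)_\epsilon)$, which tends to $0$ in $C_tH^{1/2}$
because $f$ maps bounded sets of $H^m$ to bounded sets and $m>\frac32$. The
source is paired with functions bounded in $H^{-1/2}$, so it disappears in the
limit. Both~\eqref{massid} and the inequality in (i) then extend to $H^1$
solutions by continuous dependence. The same argument with $\phi=1$ gives the
conservation laws.

Proof of (ii). Assume first that $u(0)\in L^2_c$. We use~\eqref{massid} with
$\phi=e^{2cx_1}/(1+\epsilon e^{2cx_1})$, for which
$|\phi''|+|\phi'''|\lesssim\phi'\lesssim\phi$. By~\eqref{Holder}, the nonlinear
term is at most $C\|u\sqrt{\phi'}\|_{L^2}\|u\sqrt{\phi'}\|_{H^1}$. Gronwall's
lemma and $\epsilon\to0$ give $u\in L^\infty L^2_c\cap L^2H^1_c$.

In general, let $z^n(0)\in C_c^\infty$ tend to $z(0)$ in $H^1$, and let
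$u^n(0)=z^n(0)+u(0)-z(0)$. The first case applies to $u^n$ and $z^n$. Thus
$W=e^{cx_1}(u^n-z^n)$ belongs to $L^2H^1$, and its equation gives
\[
\frac{{\rm d}}{{\rm d}t}\|W\|_{L^2}^2+2c\|\nabla W\|_{L^2}^2
\le C\|W\|_{L^2}^2+C\|g_nW\|_{L^2}\|W\|_{H^1},
\]
where $g_n=|u^n|^{p-1}+|z^n|^{p-1}$. The functions $u^n(t)$ and $z^n(t)$ stay in
a compact subset of $L^4$. Hence $g_n$ is the sum of a uniformly bounded function
and of a function as small as we wish in $L^d$. By~\eqref{Holder}, $W$ is bounded
in $L^\infty L^2\cap L^2H^1$ uniformly in $n$, and we let $n\to\infty$.
\end{proof}

\section{Modulation estimates}\label{S:Modu}

\subsection{Geometric decomposition and a priori assumptions}

\begin{proposition}\label{Prop:dec}
For every small $\kappa>0$ there is $\alpha>0$ with the following property. Let
$u\ne0$ be a solution with values in $\mathcal B_\alpha$ such that
$E(u)\le\alpha\|\nabla u(t)\|_{L^2}^2$ on an interval $I$. After possibly
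replacing $u$ by $-u$ when $d=3$, there are $C^1$ functions $(\lambda,x,b)$ on
$I$ such that $\ve=\cS_{\lambda,x}u-Q_b$ satisfies
\begin{equation}\label{dec}
(\ve,Z)=0\quad\text{for all }Z\in\cZ,\qquad |b|+\|\ve\|_{H^1}\le\kappa.
\end{equation}
Moreover, $(\lambda,x,b,\ve)$ depends continuously on $u(t)\in H^1$.
\end{proposition}

\begin{proof}
We use the variational characterization of $Q$ (see~\cite[Lemma~1]{MR1}). If
real functions $v_n$ satisfy $\|\nabla v_n\|_{L^2}=\|\nabla Q\|_{L^2}$,
\[
\limsup\|v_n\|_{L^2}\le\|Q\|_{L^2}\quad\text{and}\quad
\limsup\int\Big(\frac12|\nabla v_n|^2-\frac{|v_n|^{p+1}}{p+1}\Big)\le0,
\]
then $v_n\to Q$ in $H^1$ up to translations and signs. Hence, for small
$\alpha$, a rescaled translate of $u(t)$ is close to $\pm Q$ in $H^1$. The sign
is constant by continuity, and it is $+$ when $d=4$, since then $E(-Q)>0$.

The functions $(\cS_{\lambda,x}v-Q_b,Z)$, $Z\in\cZ$, are $C^1$ in
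$(\lambda,x,b)$ and $v\in H^{-2}$. At $(1,0,0,Q)$, their Jacobian matrix in
$(\lambda,x,b)$ is invertible by~\eqref{nondeg}. Since $u\in C^1_tH^{-2}$, the
implicit function theorem gives the result.
\end{proof}

From~\eqref{dec}, $\lambda\|\nabla u\|_{L^2}=\|\nabla Q\|_{L^2}+O(\kappa^{3/4})$.
We set
\[
s=\int_0^t\frac{{\rm d}t'}{\lambda^3(t')},\qquad
\cN=\int(|\nabla\ve|^2+\ve^2)e^{-\frac{|y|}4}\dd y.
\]
In Sections~\ref{S:Mono}--\ref{S:End2}, we work on an interval starting at
$t=0$, under the assumption
\begin{equation}\label{H}
\text{\eqref{dec} holds},\qquad\lambda(0)=1,\qquad\lambda\le2.\tag{H}
\end{equation}
Fix $K$ with $\log\frac K2\ge\frac2{2-\theta}$, and define
\[
\rho_1=\lambda^{\frac\theta2},\qquad\rho_2=\lambda^2\log\frac K\lambda,\qquad
G_j(s)=\int_0^s\frac{b^2+\cN}{\rho_j}\dd s'.
\]
For $0<\lambda\le2$, we have
\begin{equation}\label{rho}
\lambda^2\lesssim\rho_2\lesssim\rho_1\lesssim1,\qquad
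\frac{\lambda\partial_\lambda\rho_1}{\rho_1}=\frac\theta2,\qquad
1+\frac\theta2\le\frac{\lambda\partial_\lambda\rho_2}{\rho_2}\le2.
\end{equation}

\subsection{Modulation estimates}
Let
\begin{align*}
\Mod&=\Big(\frac{\lambda_s}\lambda+b\Big)\Lambda Q_b
+\Big(\frac{x_s}\lambda-\be\Big)\cdot\nabla Q_b-b_s\partial_bQ_b,\\
\mathbf m&=\Big|\frac{\lambda_s}\lambda+b\Big|
+\Big|\frac{x_s}\lambda-\be\Big|+|b_s|.
\end{align*}

\begin{lemma}\label{le:modu}
Assume~\eqref{dec} with $\kappa$ small. Then
\begin{gather}
\mathbf m\lesssim b^2+\cN^{\frac12},\qquad
|b_s+\theta b^2|\lesssim|b|^{\frac73}+|b|\cN^{\frac12}+\cN,\label{modu}\\
\frac14\|\nabla(Q_b+\ve-Q)\|_{L^2}^2-\lambda^2E(u)
\lesssim|b|+\int V\ve^2\lesssim|b|+\cN.\label{energy}
\end{gather}
\end{lemma}

\begin{proof}
From~\eqref{CP},
\begin{equation}\label{eqeps}
\partial_s\ve=\partial_1\cL\ve+\frac{\lambda_s}\lambda\Lambda\ve
+\Big(\frac{x_s}\lambda-\be\Big)\cdot\nabla\ve+\Mod+\Psi_b-\partial_1R,
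\end{equation}
where $R=f(Q_b+\ve)-f(Q_b)-V\ve$. We have $|R|\lesssim|b||\ve|+\ve^2+|\ve|^p$, so
the Sobolev inequality gives $\int|R|e^{-|y|/2}\lesssim|b|\cN^{1/2}+\cN$. We
pair~\eqref{eqeps} with $Z\in\cZ$ and use~\eqref{nondeg} and Lemma~\ref{le:Qb}.
This yields $\mathbf m\lesssim b^2+\cN^{1/2}+\kappa\mathbf m$, hence the first
estimate. For $Z=Q$, we have
$(\partial_1\cL\ve,Q)=(\Lambda Q,Q)=(\partial_jQ,Q)=0$, and so
\[
b_s(P,Q)=(\Psi_b,Q)
+O\big(|b|\mathbf m+(|b|+\mathbf m)\cN^{\frac12}+\cN\big).
\]
The second estimate follows from Lemma~\ref{le:Qb}(ii).

With $\eta=Q_b+\ve-Q$, the expansion of the energy at $Q$ reads
\[
\lambda^2E(u)=-(\eta,Q)+\frac12\|\nabla\eta\|_{L^2}^2
+O\Big(\int V\eta^2+\int|\eta|^{p+1}\Big).
\]
Here $(\eta,Q)=O(|b|)$ and
$\int|\eta|^{p+1}\lesssim\|\eta\|_{L^2}^{p-1}\|\nabla\eta\|_{L^2}^2$, which
proves~\eqref{energy}.
\end{proof}

\section{Linear estimates}\label{S:Lin}

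Let $\cA_0=\partial_1(1-\Delta)$ and $\cA v=\partial_1\cL v=\cA_0v-\partial_1(Vv)$,
acting in $L^2_a$. We use the Fourier transform
$\widehat v(\xi)=\int e^{-i\xi\cdot y}v\dd y$ for complex $\xi$, and set
$\mathsf p(\xi)=\xi_1(1+\xi\cdot\xi)$. For real $\xi$ and $\eta$,
\begin{equation}\label{Imp}
\im\mathsf p(\xi+i\eta)=\eta_1(1-|\eta|^2+3\xi_1^2+|\xi'|^2)
+2\xi_1\,\xi'\cdot\eta'.
\end{equation}
In $L^2_a$, the operator $\cA_0$ has the symbol $i\mathsf p(\xi+ia\be)$, whose
real part is at most $-\frac a2(1+|\xi|^2)$. Its domain is thus contained in
$H^2_a$, and we give $\cA$ the same domain. Moreover, solutions of
$\partial_tw=\cA_0w+g$ with $g\in L^2H^{-1}_a$ are continuous in $L^2_a$ and
satisfy
\begin{equation}\label{free}
\|w(t)\|_{L^2_a}^2+\int_0^t\|w\|_{H^1_a}^2
\lesssim\|w(0)\|_{L^2_a}^2+\int_0^t\|g\|_{H^{-1}_a}^2.
\end{equation}

\subsection{Spectral property}

\begin{proposition}\label{Prop:spec}
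The operator $\cA$ has no eigenvalue $\zeta\neq0$ with $\re\zeta\ge0$. Its
generalized kernel is $\cV$.
\end{proposition}

\begin{proof}
Let $\cA v=\zeta v$ with $\zeta\ne0$ and $\re\zeta\ge0$, and set $g=Vv$. We show
in Steps 1--4 that $v=0$.

\textbf{Step 1.} Shift of the contour. On $\im\xi=a\be$,
\begin{equation}\label{vMg}
\widehat v=M\widehat g,\qquad M(\xi)=\frac{\xi_1}{\mathsf p(\xi)+i\zeta}.
\end{equation}
Let $\mathcal C=\{\eta:|\eta'|\le\sqrt3\eta_1,\ 0<|\eta|\le a\}$, a convex set.
For $\eta\in\mathcal C$, \eqref{Imp} gives
$|\mathsf p(\xi+i\eta)+i\zeta|\ge\frac12\eta_1+\re\zeta$. Also,
$e^{\eta\cdot y}g\in H^1$ whenever $|\eta-a\be|<1$. By Cauchy's theorem,
$e^{\eta\cdot y}v\in L^2$ and~\eqref{vMg} holds on $\im\xi=\eta$, for every
$\eta\in\mathcal C$. Since $V=O(e^{-|y|})$, we also have the implication
\begin{equation}\label{gain}
e^{\eta\cdot y}v\in L^2\quad\Longrightarrow\quad
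\widehat g\text{ is holomorphic for }|\im\xi-\eta|<1.
\end{equation}

If $\re\zeta>0$, the contour can be moved to $\eta=0$, where
$|M|\lesssim(1+|\xi|^2)^{-1}$. Thus $v\in H^3$. Pairing the equation with $Q$ and
with $\cL\bar v$ gives $(v,Q)=0$ and $(\cL v,\bar v)=0$. By
Proposition~\ref{Prop:L}, $\cA^2v=0$, and so $v=0$. From now on, $\zeta=i\omega$
with $\omega\in\R\setminus\{0\}$, and
$\Sigma=\{\xi\in\mathbb C^d:\mathsf p(\xi)=\omega\}$.

\textbf{Step 2.} We claim that $\widehat g=0$ on $\Sigma\cap\R^d$. For real
$\xi'$, the function
$\Gamma(\xi)=\widehat g(\xi_1,\xi')\overline{\widehat g(\bar\xi_1,\xi')}$ is
holomorphic and bounded in $|\im\xi_1|\le a$. By Plancherel's theorem,
\[
\int_{\im\xi=a\be}M\Gamma\dd\xi=(2\pi)^d\int V|v|^2\in\R.
\]
The complex conjugate of the left-hand side is the integral of $M\Gamma$ over
$\im\xi=-a\be$, so these two integrals coincide. The cubic polynomial
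$\mathsf p(\cdot,\xi')-\omega$ has one real root $k_1(\xi')$, which has the sign
of $\omega$. Its other two roots satisfy $|\im\xi_1|\ge1$. The residue theorem
gives
\[
\int_{\R^{d-1}}\frac{k_1|\widehat g(k_1,\xi')|^2}{1+3k_1^2+|\xi'|^2}\dd\xi'=0,
\]
and the claim follows.

\textbf{Step 3.} Continuation along $\Sigma$. Let
$n_\pm=(\frac12,\pm\frac{\sqrt3}2,0,\dots,0)$. Write
$\xi=\mu n_++\nu n_-+(0,0,\xi'')$ and $c=1+\xi''\cdot\xi''$. In the coordinates
$(\mu,\nu,\xi'')$,
\[
2\mathsf p=\mu^3+c\mu+\nu^3+c\nu,\qquad 2\xi_1=\mu+\nu.
\]
Let $\nu_0\in\R$ solve $\nu_0^3+\nu_0=2\omega$. We claim that $\widehat g$
vanishes on $\Sigma$ near the point $(i,\nu_0,0)$.

The critical values of $\nu\mapsto\nu^3+\nu$ are purely imaginary. On the
half-plane $\{\omega\re(\cdot)>0\}$, this map therefore has a holomorphic inverse
$\iota$ which is real on the real axis. Consider the path in $\Sigma$ given by
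\[
\mu=it,\qquad\nu=\nu_1-i\nu_2=\iota\big(2\omega-it(1-t^2)\big),\qquad\xi''=0,
\qquad0\le t\le1.
\]
It joins $(0,\nu_0,0)$ to $(i,\nu_0,0)$. We have $\nu_1\neq0$ because
$\omega\ne0$, and $\nu_2\ne0$ for $0<t<1$. Moreover,
$|\im\xi|^2=|tn_+-\nu_2n_-|^2=t^2+t\nu_2+\nu_2^2$. The imaginary part of the
equation of $\Sigma$ becomes
\[
(t-\nu_2)\big(1-|\im\xi|^2\big)=3\nu_1^2\nu_2.
\]
The right-hand side does not vanish for $0<t<1$. By continuity, $|\im\xi|<1$ for
$0\le t<1$. At $t=1$, we have $\im\xi=n_+$. Applying~\eqref{gain} with small
$\eta\in\mathcal C$ and with $\eta=an_+\in\mathcal C$, we see that $\widehat g$
is holomorphic near the whole path.

On the path, $2\partial_\nu\mathsf p=3\nu^2+1\ne0$, so $\Sigma$ is a complex
manifold near it. Near the initial point, $\Sigma$ is a graph over $(\mu,\xi'')$
which is real for real arguments. By Step 2, $\widehat g|_\Sigma$ vanishes near
that point. The identity theorem along the path proves the claim.

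\textbf{Step 4.} Unique continuation. For real $(\nu,\xi'')$, let $k$ be the real
solution of $k^3+ck+\nu^3+c\nu=2\omega$. The roots in $\mu$ of
$\mathsf p-\omega$ are
\[
\mu_0=k,\qquad\mu_\pm=-\frac k2\pm ih,\qquad h=\sqrt{c+\tfrac34k^2}\ge1.
\]
From $(k+\nu)(k^2-k\nu+\nu^2+c)=2\omega$, we get $|k+\nu|\le2|\omega|$, and hence
$|\mu_j+\nu|\le2h+2|\omega|$. The roots are at mutual distance at least $h$.
Thus
\[
M=\sum_j\frac{r_j}{\mu-\mu_j},\qquad|r_j|\le2+2|\omega|.
\]
We use the coordinates $X=n_+\cdot y$, $Y=n_-\cdot y$, $y''$, and denote by a
tilde the Fourier transform in $(Y,y'')$. Then~\eqref{vMg} on $\im\xi=an_+$ reads
$\tilde v=\sum_jr_jE_j*\tilde g$, with convolution in $X$ and
\[
E_+=ie^{i\mu_+X}\mathbf 1_{X>0},\qquad
E_j=-ie^{i\mu_jX}\mathbf 1_{X<0}\quad\text{for }j\in\{0,-\}.
\]

Let $\tau^*=\sup\{\tau:e^{\tau X}v\in L^2\}\in[a,\infty]$, and take
$a\le\tau<\tau^*+1$. The set $\{(\nu,\xi''):h<\tau\}$ is either empty or a
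connected neighborhood of $(\nu_0,0)$, since it is an ellipsoid in the
coordinates $(k,\xi'')$. On this set, $\widehat g(\mu_+,\nu,\xi'')$ is real
analytic by~\eqref{gain}, and so it vanishes by Step 3. Where $h<\tau$, we may
therefore replace $E_+$ by $-ie^{i\mu_+X}\mathbf 1_{X<0}$. After this
replacement, all the kernels satisfy $e^{\tau X}|E_j|\le1$. Let $\varphi(X)$ be
the $L^2$ norm of $v$ in $(Y,y'')$. By the Minkowski inequality, for a.e. $X$,
\begin{equation}\label{Carleman}
e^{\tau X}\varphi(X)\le C\int_\R e^{\tau X'-|X'|}\varphi(X')\dd X'<\infty,
\end{equation}
with $C$ independent of $\tau$. This implies $\tau^*\ge\tau$. Hence
$\tau^*=\infty$, and~\eqref{Carleman} holds for all $\tau\ge a$.

Suppose that $v\ne0$, and let $X_1\le\infty$ be the supremum of the support of
$\varphi$. Choose $X_0<X_1$ with $C\int_{X_0}^{X_1}e^{-|X|}\le\frac12$.
Then~\eqref{Carleman} gives
\[
\operatorname*{ess\,sup}_{X>X_0}e^{\tau(X-X_0)}\varphi(X)
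\le2C\int_{-\infty}^{X_0}e^{a(X-X_0)-|X|}\varphi(X)\dd X.
\]
Letting $\tau\to\infty$, we obtain $\varphi=0$ on $(X_0,\infty)$, a
contradiction.

\textbf{Step 5.} The generalized kernel. We have $\cA P=\Lambda Q$,
$\cA\Lambda Q=-2\partial_1Q$ and $\cA\nabla Q=0$. If $\cA v=0$, then $\cL v=0$,
because $\partial_1$ is injective on $L^2_a$. Thus
$v=(1-\Delta)^{-1}(Vv)\in H^1$, and $v\in{\rm Span}(\nabla Q)$.

It remains to show that $\cA v\in\cV$ implies $v\in\cV$. For $j\ge2$, let
$\sigma_j=\int_{-\infty}^{y_1}\partial_jQ$. The functions $Q$ and $\sigma_j$
belong to $H^3_{-a}$ and are annihilated by $\cL\partial_1$, so they are
orthogonal to $\cA v$. Since $(P,Q)>0$, the function $\cA v$ has no component
along $P$. By parity and
\[
(\partial_jQ,\sigma_j)=\frac12\int\Big(\int_\R\partial_jQ\dd y_1\Big)^2\dd y'>0,
\]
it has no component along $\partial_jQ$ for $j\ge2$. Hence
$\cA v\in{\rm Span}(\Lambda Q,\partial_1Q)=\cA\cV$, and $v\in\cV$.
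\end{proof}

\subsection{Space-time estimate}

\begin{proposition}\label{Prop:lin}
Let $w\in C([0,t_0];L^2_a)\cap L^2(0,t_0;H^1_a)$ solve
$\partial_tw=\cA w+g+n$, where $g\in L^2H^{-1}_a$ and $n\in L^2(0,t_0;\cV)$.
Then, with a constant independent of $t_0$ and $n$,
\[
\int_0^{t_0}\|w\|_{H^1_a}^2\lesssim\|w(0)\|_{L^2_a}^2
+\int_0^{t_0}\Big(\|g\|_{H^{-1}_a}^2+\sum_{Z\in\cZ}(w,Z)^2\Big).
\]
\end{proposition}

\begin{proof}
For $\re\zeta>-\frac a4$, the operators
$R_0(\zeta)=(\zeta-\cA_0)^{-1}:H^{-1}_a\to H^1_a$ are holomorphic and uniformly
bounded. By dominated convergence, they tend strongly to $0$ as
$|\zeta|\to\infty$. The map $v\mapsto\partial_1(Vv)$ is compact from $H^1_a$ to
$H^{-1}_a$. Hence $R_0(\zeta)\partial_1V$ is compact on $H^1_a$ and tends to $0$
in norm. By the analytic Fredholm theorem,
\[
(\zeta-\cA)^{-1}=\big(1+R_0(\zeta)\partial_1V\big)^{-1}R_0(\zeta)
\]
is meromorphic in this half-plane and bounded for large $|\zeta|$, and its poles
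are eigenvalues of finite algebraic multiplicity. As $\cA-C$ is dissipative for
large $C$, the operator $\cA$ generates a $C_0$-semigroup on $L^2_a$. Let $1-\Pi$
be the Riesz projection at $0$. By Proposition~\ref{Prop:spec}, its range is
$\cV$, and $(\zeta-\cA)^{-1}\Pi:L^2_a\to H^1_a$ is holomorphic and bounded on
$\re\zeta\ge0$.

Write $w=w_0+w_1$, where $\partial_tw_0=\cA_0w_0+g$ and $w_0(0)=w(0)$. The
function $w_0$ is controlled by~\eqref{free}. Since $\Pi n=0$,
\[
\Pi w_1(t)=-\int_0^te^{(t-t')\cA}\,\Pi\,\partial_1(Vw_0(t'))\dd t'.
\]
Extending the source by zero, we deduce from the Laplace transform in time and
the Paley--Wiener theorem that
$\|\Pi w_1\|_{L^2H^1_a}\lesssim\|w_0\|_{L^2H^1_a}$. Finally,
$w-w_0-\Pi w_1\in\cV$. By~\eqref{nondeg}, its norm is bounded by its pairings
with $\cZ$, hence by $\sum_Z|(w,Z)|+\|w_0\|_{L^2_a}+\|\Pi w_1\|_{L^2_a}$.
\end{proof}

\section{Monotonicity formula}\label{S:Mono}

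The following estimate is the core of the proof.

\begin{proposition}\label{Prop:key}
There is $\kappa_0>0$ with the following property. Assume~\eqref{H} on $[0,s^*]$
with $\kappa\le\kappa_0$, and assume that $G^*:=G_1(s^*)\le\kappa_0$. Then, for
$j=1,2$,
\begin{equation}\label{key}
\int_0^{s^*}\frac{\cN}{\rho_j}\dd s\lesssim\kappa^2+(G^*)^2
+\int_0^{s^*}\frac{b^4}{\rho_j}\dd s.
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau\ge1$ be a universal constant, fixed in Step 2. We denote by $o(1)$ any
quantity which, for fixed $\tau$, tends to $0$ with $\kappa_0$.

We construct times $0=s_0<s_1<\dots$ and small global solutions $z_k$
of~\eqref{CP}. Given $s_k$ and $z_k$, let $\lambda_k=\lambda(s_k)$ and
$J_k=[s_k,\min(s_k+2\tau,s^*)]$. On $J_k$, we set
\[
r=\frac\lambda{\lambda_k},\qquad\tilde z=\cS_{\lambda,x}z_k,\qquad
w_k=(\ve-\tilde z)^{[r]}=\cS_{\lambda_k,x}(u-z_k)-Q_b^{[r]},
\]
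and
\[
A_k=\|w_k(s_k)\|_{L^2_a}^2,\qquad
\|\tilde z\|_\loc^2=\int(|\nabla\tilde z|^2+\tilde z^2)e^{-a|y|}\dd y,\qquad
D=\|\tilde z\|_\loc^2+b^4.
\]
By~\eqref{modu}, $r=1+o(1)$ on $J_k$. We start from
$z_0(0)=\cS_{1,x(0)}^{-1}\ve(0)$, so that $A_0=0$. The induction hypothesis is
\begin{equation}\label{ind}
\sup_t\|z_k(t)\|_{H^1}^2\le\kappa_0,\qquad A_k\le\kappa_0.
\end{equation}
It holds for $k=0$, since the conserved quantity $\int\mathfrak h(z)$ is
comparable to $\|z\|_{H^1}^2$ when the mass is small.

\textbf{Step 1.} Estimate at a frozen scale. We claim that, for $\sigma\le s$ in
$J_k$,
\begin{equation}\label{frozen}
\|w_k(s)\|_{L^2_a}^2+\int_\sigma^s\|w_k\|_{H^1_a}^2
\le C_0\Big(\|w_k(\sigma)\|_{L^2_a}^2+\int_\sigma^sD\Big),
\end{equation}
where $C_0\ge1$ does not depend on $\tau$.

Write $w=w_k$, $q=Q_b^{[r]}$ and $\bar z=\tilde z^{[r]}$. By
Lemma~\ref{le:Kato}(ii) with $c=a/\lambda_k$, we have
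$w\in L^\infty L^2_a\cap L^2H^1_a$. In the time variable $t'=t/\lambda_k^3$, for
which ${\rm d}t'=r^3{\rm d}s$, both $q+\bar z+w$ and $\bar z$ solve
\[
\partial_{t'}U=r^{-2}\frac{x_s}\lambda\cdot\nabla U-\partial_1(\Delta U+f(U)).
\]
Subtracting the two equations, we find
\[
\partial_{t'}w=\cA w+\Big(r^{-2}\frac{x_s}\lambda-\be\Big)\cdot\nabla w
-\partial_1(R_1+R_2)+r^{-3}(\Mod+\Psi_b)^{[r]},
\]
where
\[
R_1=f(q+\bar z+w)-f(q+\bar z)-Vw,\qquad R_2=f(q+\bar z)-f(q)-f(\bar z).
\]
The coefficient of $\nabla w$ is $o(1)$. The functions $q-Q$, $\bar z$ and $w$
are $o(1)$ in $H^1$, by~\eqref{H} and~\eqref{ind}. With
$h=|q-Q|+|\bar z|+|w|$, we have $|R_1|\lesssim(h+h^{p-1})|w|$. Thus~\eqref{Holder}
gives
\[
\|R_1\|_{L^2_a}\le o(1)\|w\|_{H^1_a}.
\]
Next, $|R_2|\lesssim|q|(|\bar z|+|\bar z|^{p-1})$ and
$e^{ay_1}|q|\lesssim e^{-a|y|}$. When $d=3$, we also use
$\|e^{-a|y|}|\bar z|^{4/3}\|_{L^2}\le\|\bar z\|_{L^2}^{1/3}
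\|e^{-a|y|}\bar z\|_{L^3}$. In both dimensions,
\[
\|R_2\|_{L^2_a}\lesssim\|\tilde z\|_\loc.
\]
By Lemma~\ref{le:Qb}, $\|\Psi_b^{[r]}\|_{H^{-1}_a}\lesssim b^2$. By the same
lemma, $r^{-3}\Mod^{[r]}$ is the sum of some $n\in\cV$ with
$\|n\|_{L^2_a}\lesssim\mathbf m$ and of a term of size $o(1)\mathbf m$ in
$L^2_a$. Since $\ve=\tilde z+w^{[1/r]}$, we have, using~\eqref{modu},
\begin{equation}\label{Nw}
\cN+\mathbf m^2\lesssim\|w\|_{H^1_a}^2+D.
\end{equation}
Last, the orthogonality conditions give
$(w,Z)=(w,Z-Z^{[r]})-(\tilde z,Z)$ for $Z\in\cZ$. Altogether,
$\partial_{t'}w=\cA w+g+n$ with
\[
\|g\|_{H^{-1}_a}^2+\sum_{Z\in\cZ}(w,Z)^2\le o(1)\|w\|_{H^1_a}^2+CD.
\]
For small $\kappa_0$, Proposition~\ref{Prop:lin} bounds the integral on the left
of~\eqref{frozen}. The pointwise term is then bounded by~\eqref{free}, applied
with the source $g+n-\partial_1(Vw)$.

\textbf{Step 2.} Change of scale. Fix $\tau=16C_0^2$. If $s_k+2\tau\ge s^*$, we
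set $s_{k+1}=s^*$ and stop. Otherwise, \eqref{ind} and~\eqref{frozen} provide
$s_{k+1}\in[s_k+\tau,s_k+2\tau]$ such that $W=w_k(s_{k+1})$ satisfies
$\|W\|_{H^1_a}\le1$. In both cases, let $I_k=[s_k,s_{k+1}]$ and
\[
B_k=\int_{I_k}D\dd s,\qquad
\gamma_k=G_1(s_{k+1})-G_1(s_k),\qquad
\delta_k=\int_{I_k}\Big|\frac{\lambda_s}\lambda\Big|\dd s.
\]
By~\eqref{modu} and the Cauchy--Schwarz inequality,
$\delta_k^2\lesssim\lambda_k^{\theta/2}\gamma_k$. With the convention
$e^{-a/0}=0$, and since $\theta<2$, it follows that
\begin{equation}\label{tiny}
e^{-a/\delta_k}\lesssim\delta_k^{4/\theta}\lesssim\lambda_k\gamma_k.
\end{equation}

Assume that we have not stopped. We define the solution $z_{k+1}$ by its value at
the time $s_{k+1}$:
\[
z_{k+1}=z_k+j_k,\qquad
j_k=\cS_{\lambda_k,x(s_{k+1})}^{-1}\big(\chi(\delta_ky_1)W\big).
\]
The cutoff is supported in $y_1\ge1/\delta_k$. Hence
\begin{equation}\label{jump}
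\|j_k\|_{H^1}\lesssim\lambda_k^{-1}e^{-a/\delta_k}\|W\|_{H^1_a}\lesssim\gamma_k.
\end{equation}
Let $S=\max_{l\le k+1}\sup_t\|z_l(t)\|_{H^1}$. Adding $j_l$ changes the conserved
quantity $\int\mathfrak h$ by $O(S\gamma_l)$, and $\sum\gamma_l\le G^*$. Thus
$S^2\lesssim\kappa^2+SG^*$, that is,
\begin{equation}\label{zbound}
\max_{l\le k+1}\sup_t\|z_l(t)\|_{H^1}\lesssim\kappa+G^*,
\end{equation}
with a constant independent of $k$.

We now estimate $A_{k+1}$. By~\eqref{frozen}, there is
$\sigma\in[s_k,s_k+\tau]$ such that
$\|w_k(\sigma)\|_{L^2_a}^2\le C_0\tau^{-1}(A_k+B_k)$. Using~\eqref{frozen} again
on $[\sigma,s_{k+1}]$, we get $\|W\|_{L^2_a}^2\le\frac1{16}A_k+CB_k$. With
$r=r(s_{k+1})$, we have $|r^{-1}-1|\le2\delta_k$ and
\[
A_{k+1}=\int e^{2ay_1/r}\big(1-\chi(\delta_ky_1)\big)^2W^2\dd y.
\]
The integrand vanishes for $y_1\ge2/\delta_k$. The weight is at most $4e^{2ay_1}$
for $|y_1|\le2/\delta_k$, and at most $e^{-2a/\delta_k}$ for
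$y_1\le-2/\delta_k$. Since $\|W\|_{L^2}\le1$, we obtain from~\eqref{tiny}
\begin{equation}\label{rec}
A_{k+1}\le\frac14A_k+CB_k+C\lambda_k^2\gamma_k^2.
\end{equation}
By~\eqref{zbound}, $B_k\lesssim\kappa_0^2$. So~\eqref{zbound} and~\eqref{rec}
give~\eqref{ind} for $k+1$ when $\kappa_0$ is small. The construction reaches
$s^*$ after finitely many steps. From now on, $z=z_k$ on $I_k$.

\textbf{Step 3.} Energy flux of $z$. We claim that
\begin{equation}\label{flux}
\int_0^{s^*}\frac{\|\tilde z\|_\loc^2}{\rho_2}\dd s\lesssim(\kappa+G^*)^2.
\end{equation}
Let $\psi$ be a primitive of $1/\cosh(ay_1/2)$, and define
\[
\mathcal F=\int\mathfrak h(z)\psi(y_1)\dd x,\qquad
\mathcal D=\int(|\nabla z|^2+z^2)\psi'(y_1)\dd x,\qquad
y_1=\frac{x_1-x_1(t)}{\lambda(t)}.
\]
On almost every hyperplane $x_1={\rm const}$, the embedding
$H^1(\R^{d-1})\subset L^{\frac{2d}{d-2}}$ gives
\[
\int|z|^{p+1}\dd x'\lesssim\|z\|_{L^2_{x'}}^{p-1}\|z\|_{H^1_{x'}}^2,
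\qquad\text{and}\qquad\|z\|_{L^2_{x'}}\le\|z\|_{H^1(\R^d)}=o(1).
\]
Hence $\int\mathfrak h(z)\dd x'$ lies between $\frac12$ and $2$ times
$\int(|\nabla z|^2+z^2)\dd x'$. We apply Lemma~\ref{le:Kato}(i) on $I_k$, using
$|\psi'''|+(\psi'')^2/\psi'\le\frac{a^2}2\psi'$ and $x_{1s}/\lambda\ge\frac12$.
This gives the monotonicity formula
\begin{align*}
\frac{{\rm d}\mathcal F}{{\rm d}s}
&\le-\int\mathfrak h(z)\Big(\frac{x_{1s}}\lambda
+\frac{\lambda_s}\lambda y_1\Big)\psi'(y_1)\dd x+\frac{a^2}2\mathcal D\\
&\le-\frac18\mathcal D+C\Big(\frac{\lambda_s}\lambda\Big)^2\|z\|_{H^1}^2.
\end{align*}
In the last line, we used
$2|y_1\lambda_s/\lambda|\le\frac1{16}+16y_1^2(\lambda_s/\lambda)^2$ and the
boundedness of $y_1^2\psi'$. Now $|\mathcal F|\lesssim(\kappa+G^*)^2$, and
by~\eqref{jump} the sum of the jumps of $\mathcal F$ obeys the same bound. Also,
$\int(\lambda_s/\lambda)^2\dd s\lesssim G^*$. Therefore
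\[
\int_0^{s^*}\mathcal D\dd s\lesssim(\kappa+G^*)^2,\qquad\text{where}\quad
\mathcal D=\frac1{\lambda^2}\int(|\nabla\tilde z|^2+\lambda^2\tilde z^2)\psi'(y_1)\dd y.
\]

It remains to use the following inequality, valid for $v\in H^1(\R^{d-1})$ and
$0<\lambda\le2$:
\begin{equation}\label{Hardy}
\int v^2e^{-\frac a2|y'|}\dd y'\lesssim
\log\frac K\lambda\int(|\nabla v|^2+\lambda^2v^2)\dd y'.
\end{equation}
To prove it, bound the part of $v$ with frequencies $|\xi'|>1$ in $L^2$ by
$\|\nabla v\|_{L^2}$. Bound the other part in $L^\infty$ by the Cauchy--Schwarz
inequality, noting that
$\int_{|\xi'|\le1}(|\xi'|^2+\lambda^2)^{-1}\dd\xi'\lesssim\log\frac K\lambda$
because $d-1\ge2$. Since $e^{-a|y|}\le\psi'(y_1)e^{-a|y'|/2}$,
inequality~\eqref{Hardy} gives $\|\tilde z\|_\loc^2\lesssim\rho_2\mathcal D$.
This proves~\eqref{flux}.

\textbf{Step 4.} Conclusion. On each $I_k$, the function $\rho_j$ varies by a
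factor at most $2$. We divide~\eqref{rec} by $\rho_j(s_{k+1})$ and sum over $k$.
Using $A_0=0$ and $\lambda^2\lesssim\rho_j$, we get
\[
\sum_k\frac{A_k}{\rho_j(s_k)}\lesssim\sum_k\frac{B_k}{\rho_j(s_k)}+(G^*)^2.
\]
Then~\eqref{frozen} and~\eqref{Nw} give
\[
\int_0^{s^*}\frac\cN{\rho_j}\lesssim\sum_k\frac{A_k+B_k}{\rho_j(s_k)}
\lesssim(G^*)^2+\int_0^{s^*}\frac{\|\tilde z\|_\loc^2+b^4}{\rho_j}.
\]
Since $\rho_2\lesssim\rho_j$, estimate~\eqref{key} follows from~\eqref{flux}.
\end{proof}

\section{End of the proof of Theorem~\ref{MT}}\label{S:End}

\subsection{Consequences of the monotonicity formula}
We write $G=G_2$. The constants in the next lemma are universal.

\begin{lemma}\label{le:cons}
Assume~\eqref{H} on $[0,s^*]$, with $\kappa$ sufficiently small.
\begin{enumerate}
\item On $[0,s^*]$, we have $|b|\lesssim\kappa\lambda^{\theta/2}$ and
\[
\int_0^s\frac\cN{\rho_2}\lesssim\kappa^2+\int_0^s\frac{b^4}{\rho_2},\qquad
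cG-C\kappa\le\frac b{\rho_2}\le CG+C\kappa.
\]
\item If $G(\bar s)=1$ for some $\bar s$, then on $[\bar s,s^*]$ we have $b>0$
and $\lambda\le C_*G^{-1/2}$. Moreover,
\[
\int_{\bar s}^{s^*}\Big(b^{\frac43}+\cN^{\frac12}+\frac\cN b\Big)\dd s\lesssim1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). By~\eqref{modu},
\begin{equation}\label{brho}
\rho_j\frac{{\rm d}}{{\rm d}s}\Big(\frac b{\rho_j}\Big)
=\Big(\frac{\lambda\partial_\lambda\rho_j}{\rho_j}-\theta\Big)b^2
+O\big(|b|^{\frac73}+|b|\cN^{\frac12}+\cN\big).
\end{equation}
By~\eqref{rho}, the coefficient of $b^2$ equals $-\frac\theta2<0$ for $j=1$, and
it is at least $1-\frac\theta2>0$ for $j=2$. As long as $G_1\le\kappa_0$, we
integrate~\eqref{brho} and use Young's inequality, \eqref{key} and
$\int b^4/\rho_j\le\kappa^2G_j$. We obtain
\[
cG_1\le-\frac b{\rho_1}+C(\kappa+G_1^2),\qquad
cG_2\le\frac b{\rho_2}+C(\kappa+G_1^2).
\]
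The second inequality gives $-b\lesssim(\kappa+G_1^2)\rho_2$. Since
$\rho_2\lesssim\rho_1$, the first one then gives $G_1\lesssim\kappa+G_1^2$. For
$\kappa\ll\kappa_0$, a continuity argument shows that $G_1\lesssim\kappa$ on the
whole interval. Finally, \eqref{brho} also implies
$|b|/\rho_j\lesssim\kappa+G_j$. All the assertions in (i) follow.

Proof of (ii). For $s\ge\bar s$, part (i) gives $b\approx\rho_2G$. Hence
$G\lesssim\lambda^{-2}$, and
\[
b\lesssim\lambda^{\frac\theta2}\lesssim G^{-\frac\theta4},\qquad
G_s\ge\frac{b^2}{\rho_2}\gtrsim bG.
\]
For every $\epsilon>0$, it follows that
\begin{equation}\label{bG}
\int_{\bar s}^{s^*}bG^{-\epsilon}\dd s
\lesssim\int_{\bar s}^{s^*}G_sG^{-1-\epsilon}\dd s\le\frac1\epsilon.
\end{equation}
The choice $\epsilon=\frac\theta{12}$ bounds $\int b^{4/3}$. Next, let
$H(s)=\int_0^s\cN/\rho_2$. By (i), for $s\ge\bar s$,
\[
H\lesssim1+\int_{\bar s}^sb^2G_s\lesssim G^{1-\frac\theta2}.
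\]
Integrating by parts, we obtain
\[
\int_{\bar s}^{s^*}\frac\cN bG^{\frac\theta4}
\approx\int_{\bar s}^{s^*}H_sG^{\frac\theta4-1}
\lesssim1+\int_{\bar s}^{s^*}G_sG^{-1-\frac\theta4}\lesssim1.
\]
We conclude with~\eqref{bG} and
$\cN^{1/2}\le bG^{-\theta/4}+\cN b^{-1}G^{\theta/4}$.
\end{proof}

We now fix $\kappa$ as in Lemma~\ref{le:cons}, and then $\alpha$ as in
Proposition~\ref{Prop:dec}.

\subsection{Rigidity of the dynamics}

\begin{proposition}\label{Prop:rig}
Assume~\eqref{H} on the maximal interval $[0,T)$. Then $s$ ranges over
$[0,\infty)$, and one of the following holds.
\begin{enumerate}
\item $G(s)\to\infty$, and $u$ blows up in the stable regime.
\item $G\le1$ on $[0,\infty)$, and
\begin{equation}\label{slow}
\int_0^\infty\Big(b^2+\cN+\Big(\frac{\lambda_s}\lambda\Big)^2\Big)
\frac{{\rm d}s}{\rho_2}<\infty.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $s$ is bounded. Then $T<\infty$, and $|\lambda_s/\lambda|\le1$ shows
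that $\lambda$ is bounded from below. This contradicts~\eqref{blowcri}. If
$G\le1$ everywhere, then~\eqref{slow} follows from~\eqref{modu}.

Otherwise, $G(\bar s)=1$ for some $\bar s$. By~\eqref{modu} and
Lemma~\ref{le:cons}(ii), the functions
\[
\frac{{\rm d}}{{\rm d}s}\log\frac b{\lambda^\theta},\qquad
\frac{\lambda_s}\lambda+b,\qquad x_{2s},\dots,x_{ds}
\]
are integrable on $[\bar s,\infty)$. Thus $b/\lambda^\theta\to\ell_0\in(0,\infty)$,
and $x_2,\dots,x_d$ converge. Moreover, $\lambda/\lambda_0\to1$, where
$\lambda_0=c_0\exp(-\int_{\bar s}^sb)$ for a suitable $c_0>0$. Hence
\[
\frac{{\rm d}}{{\rm d}t}\lambda_0^{3-\theta}
=-(3-\theta)\frac{b\lambda_0^{3-\theta}}{\lambda^3}\to-(3-\theta)\ell_0
\quad\text{as }t\uparrow T.
\]
This forces $T<\infty$. By~\eqref{blowcri}, $\lambda\to0$, and so
\[
\frac{\lambda(t)}{(T-t)^\beta}\to\ell=\big((3-\theta)\ell_0\big)^\beta.
\]
Also, $G\approx b/\rho_2\to\infty$, because $\theta<2$.

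For $\varphi\in C_c^\infty$, the function $(\ve,\varphi)$ is Lipschitz in $s$
by~\eqref{eqeps}. It is integrable because $\cN^{1/2}$ is. Hence it tends to $0$,
and $\ve\rightharpoonup0$ in $H^1$. By compactness, $\int\ve^2e^{-|y|/4}\to0$.
Now~\eqref{energy} gives $\cS_{\lambda,x}u\to Q$ in $\dot H^1$. In particular
$\cN\to0$, and~\eqref{modu} gives $\lambda^2x_{1t}=x_{1s}/\lambda\to1$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{MT}]
\textbf{Step 1.} The dichotomy. Let $u_0\in\mathcal B_\alpha$ and $T<\infty$.
By~\eqref{blowcri}, Proposition~\ref{Prop:dec} applies on some interval
$[t_0,T)$, and $\lambda(t)\to0$. We take as new initial time a point where
$\lambda$ attains its maximum over $[t_0,T)$, and we rescale so that this maximum
equals $1$. Then~\eqref{H} holds, with $\lambda\le1$.

Case (i) of Proposition~\ref{Prop:rig} is the Stable scenario. In case (ii),
\eqref{slow} reads
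\[
\int_0^T\frac{\lambda_t^2}{\lambda\log(K/\lambda)}\dd t<\infty.
\]
By the Cauchy--Schwarz inequality on $[t,T)$,
\[
\Big(\frac{\lambda}{\log(K/\lambda)}\Big)^{\frac12}
\approx\int_0^{\lambda(t)}\frac{{\rm d}r}{\sqrt{r\log(K/r)}}
=o\big(\sqrt{T-t}\big).
\]
At each time close to $T$, either $\lambda\le(T-t)^2$ or
$\log(K/\lambda)\lesssim|\log(T-t)|$. Hence $\lambda=o((T-t)|\log(T-t)|)$, which
is the Fast scenario. The two scenarios exclude each other because $\beta<1$.

\textbf{Step 2.} Stability. Let $u$ blow up in the stable regime, and normalize
it as in Step 1. By continuous dependence, it suffices to perturb $u$ at the new
initial time. Taking $t_0$ close to $T$, we may assume that the rescaled energy
satisfies $|E(u)|<\frac\alpha{32}\|\nabla Q\|_{L^2}^2$. By Step 1, case (ii) is
excluded. So there is $t_1<T$ at which $G>\max(1,C_*^2)$.

Let $u^\sharp(0)\in\mathcal B_\alpha$ be sufficiently close to $u(0)$ in $H^1$.
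After a rescaling close to the identity, $\lambda^\sharp(0)=1$ and $E(u^\sharp)$
obeys the same bound as $E(u)$. By continuity, $u^\sharp$ satisfies~\eqref{H} on
$[0,t_1]$, and $G^\sharp>\max(1,C_*^2)$ at $t_1$. For $t\ge t_1$, as long
as~\eqref{H} holds, Lemma~\ref{le:cons}(ii) gives $\lambda^\sharp\le1$. Then
$\|\nabla u^\sharp\|_{L^2}\ge\frac12\|\nabla Q\|_{L^2}$, so that
$E(u^\sharp)\le\frac\alpha8\|\nabla u^\sharp\|_{L^2}^2$. Both the hypothesis of
Proposition~\ref{Prop:dec} and the bound $\lambda^\sharp\le2$ are thus strictly
improved. Hence~\eqref{H} holds on the maximal interval of $u^\sharp$. As
$G^\sharp$ exceeds $1$, Proposition~\ref{Prop:rig} shows that $u^\sharp$ blows up
in the stable regime.
\end{proof}

\section{End of the proof of Theorem~\ref{MT2}}\label{S:End2}

Let $u_0\in\mathcal B_\alpha$ with $E(u_0)<0$. Proposition~\ref{Prop:dec} applies
on the whole interval $[0,T)$, and~\eqref{energy} gives
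\begin{equation}\label{neg}
\lambda^2|E(u)|\lesssim|b|+\cN.
\end{equation}
In particular, $\lambda$ is bounded. We take as new initial time a point where
$\lambda\ge\frac12\sup\lambda$, and we rescale so that~\eqref{H} holds on
$[0,T)$. It suffices to exclude case (ii) of Proposition~\ref{Prop:rig}.

Assume~\eqref{slow}. By~\eqref{neg}, $\lambda^4E(u)^2\lesssim b^2+\cN$, and
therefore
\begin{equation}\label{contra}
\int_0^\infty\frac{\lambda^4}{\rho_2}\dd s<\infty.
\end{equation}
Since $\lambda^2/\rho_2=1/\log(K/\lambda)$, the Cauchy--Schwarz inequality gives
\[
\int_0^\infty\Big|\frac{{\rm d}}{{\rm d}s}\log\log\frac K\lambda\Big|\dd s
\le\Big(\int_0^\infty\Big(\frac{\lambda_s}\lambda\Big)^2
\frac{{\rm d}s}{\rho_2}\Big)^{\frac12}
\Big(\int_0^\infty\frac{\lambda^4}{\rho_2}\dd s\Big)^{\frac12}<\infty.
\]
Hence $\lambda$ is bounded from below on $[0,\infty)$, which
contradicts~\eqref{contra}. Theorem~\ref{MT2} is proved.\qed

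\appendix
\section{The Cauchy problem in dimension three}\label{App}

We prove Proposition~\ref{Prop:Cauchy} for $d=3$, by the smoothing and maximal
function method used in~\cite{RV,LR}. Let $0<T\le1$, $\epsilon=\frac1{100}$ and
$U(t)=e^{-t\partial_1\Delta}$. Let $P_N$, $N=1,2,4,\dots$, be the inhomogeneous
Littlewood--Paley projections, and write $u_N=P_Nu$ and
$u_{\le N}=\sum_{M\le N}u_M$. We abbreviate $L^q_{x_1}L^r_{x',t}$, with
$t\in[0,T]$, by $L^qL^r$.

\subsection{Linear estimates}
Ribaud--Vento~\cite[\S3]{RV} proved that
\[
\|\nabla U(t)\varphi\|_{L^\infty L^2}\lesssim\|\varphi\|_{L^2},\qquad
\|U(t)\varphi_N\|_{L^2L^\infty}\lesssim N^{1+\epsilon}\|\varphi_N\|_{L^2}.
\]
We interpolate the first bound (Bernstein's inequality if $N=1$) with the
conservation of the $L^2$ norm. For any interval $I\subset[0,T]$, this gives
\begin{equation}\label{L6}
\|\mathbf 1_IU(t)\varphi_N\|_{L^6L^2}
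\lesssim|I|^{\frac16}N^{-\frac23}\|\varphi_N\|_{L^2}.
\end{equation}
Let $Y=L^{6/5}L^2$, $\|u\|_{X^\sigma}=\sup_NN^\sigma\|u\|_{X_N}$ and
\[
\|u\|_{X_N}=\|u_N\|_{L^\infty_tL^2_x}+N^{\frac23}\|u_N\|_{L^6L^2}
+N^{-1-\epsilon}\|u_N\|_{L^2L^\infty}.
\]
Then $\|U(t)\varphi\|_{X_N}\lesssim\|\varphi_N\|_{L^2}$. We claim that
\begin{equation}\label{Duhamel}
\Big\|\int_0^tU(t-t')\partial_1g(t')\dd t'\Big\|_{X_N}
\lesssim T^{\frac16}N^{\frac13}\|g_N\|_Y.
\end{equation}
As in~\cite{CK}, split $\{t'<t\}$ into the rectangles $I\times J$, where $I$ and
$J$ are the left and right halves of a dyadic subinterval of $[0,T]$. By the dual
of~\eqref{L6}, one rectangle contributes at most
$C|I|^{1/6}N^{1/3}\|\mathbf 1_Ig_N\|_Y$. For a fixed length, the intervals $I$
are disjoint, and so are the intervals $J$. By Minkowski's inequality,
$\sum_I\|\mathbf 1_Ig_N\|_Y^2\le\|g_N\|_Y^2$, and each of the three norms in
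$X_N$ satisfies $\|\sum_J\mathbf 1_Jv_J\|^2\le\sum_J\|v_J\|^2$. Summing over the
lengths $2^{-n}T$ proves~\eqref{Duhamel}.

\subsection{Nonlinear estimates}
Let $\|u\|_{X^1},\|v\|_{X^1}\le R$ and $\sigma\in\{1,\frac85\}$. We claim that
\begin{align}
\|P_Nf(u)\|_Y&\lesssim N^{-\frac13-\sigma-\epsilon}R^{\frac43}\|u\|_{X^\sigma},
\label{NL1}\\
\|P_N(f(u)-f(v))\|_Y&\lesssim N^{-\frac56}R^{\frac43}\|u-v\|_{X^{1/2}}.
\label{NL2}
\end{align}
We use throughout the H\"older inequality
\[
\big\||g_1|^{\frac13}g_2g_3\big\|_Y
\le\|g_1\|_{L^2L^\infty}^{\frac13}\|g_2\|_{L^2L^\infty}\|g_3\|_{L^6L^2},
\]
together with Bernstein's inequalities, which hold in these translation
invariant spaces. The function $\Theta_N=\sum_{M\le N}(|u_M|+|v_M|)$ satisfies
$\|\Theta_N\|_{L^2L^\infty}\lesssim N^\epsilon R$.

To prove~\eqref{NL1}, write
$f(u)=f(u_{\le N})+\sum_{M>N}(f(u_{\le M})-f(u_{\le M/2}))$. We omit the factor
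$R^{4/3}\|u\|_{X^\sigma}$ from the bounds. The term of index $M$ is
$O(\Theta_M^{4/3}|u_M|)$, so its norm is $O(M^{2\epsilon-2/3-\sigma})$. The term
$f(u_{\le1})$ is treated in the same way. For $N\ge2$, we have
$\|P_Nf(u_{\le N})\|_Y\lesssim N^{-2}\|\nabla^2f(u_{\le N})\|_Y$ and
\[
|\nabla^2f(u_{\le N})|\lesssim\Theta_N^{\frac43}\sum_{M\le N}|\nabla^2u_M|
+\Theta_N^{\frac13}\sum_{L\le M\le N}|\nabla u_L||\nabla u_M|.
\]
With the factor of frequency $M$ in $L^6L^2$, the norm of the right-hand side is
$O(N^{2\epsilon}\sum_{M\le N}M^{4/3-\sigma})$. The total is
$O(N^{2\epsilon}(N^{-2/3-\sigma}+N^{-2}))$, which implies~\eqref{NL1}.

To prove~\eqref{NL2}, let $w=u-v$ and $D_M=f(u_{\le M})-f(v_{\le M})$. We omit
the factor $R^{4/3}\|w\|_{X^{1/2}}$. We have
\begin{align*}
|D_M-D_{M/2}|&\lesssim\Theta_M^{\frac43}|w_M|
+\Theta_M^{\frac13}\sum_{L\le M}|w_L||v_M|,\\
|\nabla D_N|&\lesssim\Theta_N^{\frac43}\sum_{L\le N}|\nabla w_L|
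+\Theta_N^{\frac13}\sum_{L,M\le N}|w_L||\nabla v_M|.
\end{align*}
The first line has norm $O(M^{2\epsilon-7/6})$, and $D_1$ has norm $O(1)$. In the
second line, $\|\nabla w_L\|_{L^6L^2}$ contributes $L^{-1/6}$. In the double sum,
we put the factor of higher frequency in $L^6L^2$. This gives
$L^{1/2+\epsilon}M^{-2/3}$ if $L\le M$, and $L^{-7/6}M^{1+\epsilon}$ if $L>M$.
All these bounds are summable, so $\|\nabla D_N\|_Y\lesssim N^{2\epsilon}$. Hence
$\|P_N(f(u)-f(v))\|_Y\lesssim N^{2\epsilon-1}$, which implies~\eqref{NL2}.

\subsection{Conclusion}
Let $R=C\|u_0\|_{H^1}$ and $T^{1/6}R^{4/3}\ll1$.
By~\eqref{Duhamel}--\eqref{NL2}, the Duhamel map preserves the ball of radius $R$
of $X^1$. It is a contraction there for the distance of $X^{1/2}$, for which this
ball is complete. This gives existence, uniqueness in $X^1$, and Lipschitz
dependence on the data in $X^{1/2}$. By~\eqref{NL1}, the function $u-U(t)u_0$ is
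bounded in $X^{1+\epsilon}$, and its dyadic pieces are continuous in time. Thus
$u\in C([0,T];H^1)$, and continuous dependence in this space follows by
interpolation. If $u_0\in H^{8/5}$, then~\eqref{NL1} with $\sigma=\frac85$ bounds
the Picard iterates in $X^{8/5}$ on the same interval. It follows that
$u-U(t)u_0\in X^{8/5+\epsilon}$, and hence $u\in C([0,T];H^{8/5})$.\qed

\end{document}
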